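\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title[Sharp stability for cscK metrics]{Sharp Stability for Constant Scalar Curvature K\"ahler Metrics and the Torus Stability Problem}
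\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Constant scalar curvature K\"ahler (cscK) metrics are unique in their class up to automorphisms, but it has not been known whether every metric of almost constant scalar curvature is close to one of them. The available compactness theorems need a bound on the entropy and high integrability of the scalar curvature, and neither is given in this problem.

We prove that, in any K\"ahler class containing a cscK metric, the $L^1$ norm of $S-\bar S$ controls linearly the $L^1$ distance of the metric, and of all its exterior powers, from those of a cscK metric. No a priori bound is assumed, and the exponent is optimal. In particular, the Calabi functional is quadratically stable in such a class. On complex tori the estimate is uniform in the complex structure and the class. This proves the K\"ahler case of Gromov's torus stability conjecture in the $L^1$ topology, with the sharp rate. The proof adapts the duality and weak decomposition method that Chen, Lu and Tang introduced for critical points of the Hardy--Littlewood--Sobolev inequality.
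\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$. The scalar curvature $S(\omega')=\tr_{\omega'}\Ric(\omega')$ of a K\"ahler metric $\omega'\in[\omega]$ has a mean value $\bar S$ that depends only on the class. Calabi \cite{Ca} proposed to find canonical metrics by minimizing
\[
\operatorname{Ca}(\omega')=\int_X\big(S(\omega')-\bar S\big)^2\,\omega'^n .
\]
The zeros of this functional are the cscK metrics, that is, the solutions of
\begin{equation}\label{csck}
S(\omega')=\bar S .
\end{equation}
This is the Euler--Lagrange equation of Mabuchi's K-energy $\cK$, recalled in Section 2. Let $\cM$ be the set of its solutions in $[\omega]$, and let $G$ be the identity component of the automorphism group of $X$. Following work of Bando--Mabuchi, Chen, Donaldson and Chen--Tian, Berman and Berndtsson \cite{BB} proved that the elements of $\cM$ minimize $\cK$ and that
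\[
\cM=\emptyset\qquad\text{or}\qquad \cM=\{g^*\omega_*:\ g\in G\}\ \text{ for one cscK metric }\omega_* .
\]

\subsection{Stability problem of critical points}
A classification theorem raises two stability questions, one for almost minimizers and one for almost solutions. For the Sobolev inequality the first was answered by Bianchi and Egnell \cite{BE}. The second was answered qualitatively by Struwe \cite{St}, and with the sharp rate for one bubble by Ciraolo, Figalli and Maggi \cite{CFM}. Their theorem concerns metrics of almost constant scalar curvature in the conformal class of the sphere. These results use Hilbert norms. Recently Chen, Lu and Tang \cite{CLT} treated a non-Hilbertian case, the Hardy--Littlewood--Sobolev (HLS) equation.

\medskip
\noindent\textbf{Theorem A} (\cite{CLT}). \textit{Let $0<s<m/2$ and $p=\frac{2m}{m+2s}$. If $\int_{\mathbb R^m}|f|^p$ lies between $\frac12$ and $\frac32$ times its value on a bubble, then the $L^p$ distance from $f$ to the set of signed bubbles is at most $C_{m,s}\||f|^{p-2}f-(-\Delta)^{-s}f\|_{L^{p'}}$.}
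\medskip

The K-energy is a nonlinear relative of the HLS functional. By Yau's theorem it may be regarded as a function of the volume form, and on $\mathbb{CP}^1$ it then becomes the deficit in the logarithmic HLS inequality; see \cite{Be1}. Its almost minimizers are governed by a theorem of Berman, Darvas and Lu. Here $I$ is Aubin's energy and $\mathcal E^1$ is the space of finite energy potentials.

\medskip
\noindent\textbf{Theorem B} (\cite[Theorems 1.4 and 1.5]{BDL2}). \textit{Let $\omega$ be cscK. There are $c,C>0$ such that
\[
\cK(\omega')\ge c\inf_{g\in G}I(g^*\omega')-C
\]
for all K\"ahler metrics $\omega'\in[\omega]$. Every minimizer of $\cK$ on $\mathcal E^1$ is a potential of $g^*\omega$ for some $g\in G$.}
\medskip

Much less is known about almost solutions of \eqref{csck}. Chen and Cheng \cite{CC} proved compactness for metrics with bounded entropy and bounded scalar curvature. The second bound has been relaxed to an $L^p$ bound, for large $p$ in \cite{LS} and for $p>n$ in \cite{LZZ}. On surfaces, for classes in the so-called controlled cone, small Calabi energy bounds the Sobolev constant; see \cite{LW,LWZ} for recent results in that setting. For a general cscK class with $n\ge2$, we know of no result in the literature which shows even that the minimizing sequences of $\operatorname{Ca}$ converge modulo $G$.

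The case of tori belongs to a well-known problem. A torus of nonnegative scalar curvature is flat, by Schoen--Yau and Gromov--Lawson. Gromov \cite{Gr} conjectured that suitably normalized tori of almost nonnegative scalar curvature subconverge to flat tori in some weak sense. Sormani's formulation \cite{So} includes in the normalization an upper bound for the volume and a lower bound for the areas of closed minimal hypersurfaces. Lee, Naber and Neumayer \cite{LNN} showed that the distance functions need not converge to the flat one. For K\"ahler metrics on a complex torus, Chu and Lee \cite{CL} proved weak subconvergence of non-collapsing sequences whose scalar curvature is pointwise almost nonnegative.

\subsection{Stability problem of the cscK equation and our main results}
For a K\"ahler metric $\omega'\in[\omega]$ put
\[
\Gamma(\omega')=\int_X|S(\omega')-\bar S|\,\omega'^n,\qquad
d(\omega',\cM)=\inf_{\omega_*\in\cM}\sum_{j=1}^n\int_X|\omega'^j-\omega_*^j|_{\omega_*}\,\omega_*^n .
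\]
The term $j=1$ compares the metric tensors and the term $j=n$ compares the volume forms.

\begin{theorem}\label{main}
Suppose that $[\omega]$ contains a cscK metric. There is a constant $C=C(X,[\omega])$ such that every K\"ahler metric $\omega'\in[\omega]$ satisfies
\[
d(\omega',\cM)\le C\int_X|S(\omega')-\bar S|\,\omega'^n .
\]
In particular $\operatorname{Ca}(\omega')\ge c\,d(\omega',\cM)^2$ for some $c>0$, and every minimizing sequence of the Calabi functional converges in $L^1$, modulo $G$, to a cscK metric.
\end{theorem}

\begin{remark}
Nothing is assumed about the energy, entropy, diameter or Sobolev constant of $\omega'$. Since $\Gamma(\omega')=2\int_X(S(\omega')-\bar S)_-\,\omega'^n$, a one-sided bound $S(\omega')\ge\bar S-\eps$ already gives $d(\omega',\cM)\le C\eps$. The constant $C$ comes from a compactness argument and is not explicit.
\end{remark}

On tori we determine how the constant depends on the complex structure and the class. Let $\sys(\omega')$ be the infimum of the $\omega'$-areas of the closed oriented real hypersurfaces that are nonzero in homology.

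\begin{theorem}\label{torus}
Let $\omega'$ be a K\"ahler metric on a complex torus $X$ of dimension $n$, and let $\omega$ be the flat metric in its class. Then
\begin{equation}\label{toruseq}
\sum_{j=1}^n\int_X|\omega'^j-\omega^j|_\omega\,\omega^n\le C_n\diam(X,\omega)^2\int_XS(\omega')_-\,\omega'^n ,
\end{equation}
and $\diam(X,\omega)\le C_n\Vol(\omega')/\sys(\omega')$, where $C_n$ depends only on $n$.
\end{theorem}

\begin{corollary}\label{gromov}
Let $(X_k,\omega_k')$ be K\"ahler manifolds diffeomorphic to $\mathbb T^{2n}$, with $\Vol(\omega'_k)$ bounded above, $\sys(\omega'_k)$ bounded away from zero, and $\int S(\omega'_k)_-\,\omega_k'^n\to0$. After passing to a subsequence and pulling back by diffeomorphisms, the metrics and their volume forms converge in $L^1$ to those of a flat torus.
\end{corollary}

\begin{remark}
The linear rate is optimal, and so is the factor $\diam(X,\omega)^2$ on every torus. To see this, take $\omega'=\omega+t\,\ddb\psi$ with $t\to0$, where $\psi$ is a first nonconstant eigenfunction of the flat Laplacian. Corollary \ref{gromov} is Gromov's conjecture for K\"ahler metrics, with $L^1$ as the weak topology. We make no claim about non-K\"ahler metrics or about intrinsic flat convergence.
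\end{remark}

The method also gives a converse. In a class without cscK metrics, almost solutions must concentrate a definite part of their volume.

\begin{theorem}\label{exist}
For every $(X,\omega)$ there is $\eta_*>0$ with the following property. Suppose that $\omega_k\in[\omega]$ are K\"ahler metrics with $\Gamma(\omega_k)\to0$, and that for some $L<\infty$
\[
\int_{\{\omega_k^n>L\omega^n\}}\omega_k^n\le\eta_*\qquad\text{for all }k .
\]
Then $[\omega]$ contains a cscK metric.
\end{theorem}

The proof rests on two ideas taken from \cite{CLT}. The first is to prove Struwe type compactness in the dual variable, which can be cut into pieces although the original unknown cannot. Our dual variable is the volume form. We cut off its highest part, which has mass $O(\Gamma)$, and recover a metric from the rest by Yau's theorem. The new metric turns out to be an almost minimizer of $\cK$, however large the K-energy of the original one was (Lemma \ref{dual}). Theorem B then applies.

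The second idea is to choose the nearby solution by orthogonality in a weak Hilbert norm, check that this costs only a constant factor in the strong distance, and prove stability in the strong distance. Our weak norm is the $L^2$ norm of the potential. The new difficulty is to linearize a fully nonlinear fourth order equation when the metrics are close only in $L^1$. We do this by showing that the set where the metric is far from the cscK metric carries a mass of higher order than the distance (Lemma \ref{expansion}).

Several tools come from elsewhere. The auxiliary Monge--Amp\`ere equation in Lemma \ref{level} is an idea of Chen and Cheng \cite{CC}, adapted to level sets by Guo, Phong and Tong \cite{GPT}. The comparison potential in Lemma \ref{dual} is a rooftop envelope \cite{Da}, smoothed by the method of Berman \cite{Be2}. The truncations in Section 3 follow the theory of elliptic equations with $L^1$ data \cite{BG}.

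Section 2 contains the compactness result and the proof of Theorem \ref{exist}. Section 3 contains the local stability estimate and the proofs of the other results. Three auxiliary lemmas are proved in Section 4.

\section{Struwe type compactness for the cscK equation without entropy assumption}
By scaling we assume $\int_X\omega^n=1$. The measure $|A|$ of a set and the norms $\|\cdot\|_p$ refer to $\omega$, and $\|\cdot\|$ is the total variation norm of a measure. Constants $C,c>0$ depend only on $(X,\omega)$. The goal of this section is the following lemma.

\begin{lemma}\label{struwe}
Let $\omega$ be cscK, and let $\omega_k\in[\omega]$ be K\"ahler metrics with $\Gamma(\omega_k)\to0$. Along a subsequence there are $g_k\in G$ such that $\|g_k^*\omega_k^n-\omega^n\|\to0$.
\end{lemma}

Until its proof, $\omega$ is an arbitrary K\"ahler metric. Let $\cH$ be the set of smooth functions $u$ with $\omega_u=\omega+\ddb u>0$. We use the same symbol for a functional of $u$ and of $\omega_u$. For $\vp\in\cH$ write
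\[
\mu=\omega_\vp^n=f\omega^n,\qquad F=\log f,\qquad \tr_\vp=\tr_{\omega_\vp},\qquad \Delta_\vp=\tr_\vp\ddb .
\]
Then
\begin{equation}\label{eqF}
\Delta_\vp F=-S(\omega_\vp)+\tr_\vp\Ric(\omega).
\end{equation}
The K-energy is $\cK=\Ent+\cJ$, where $\Ent(\vp)=\int F\,d\mu$, $\cJ(0)=0$, and
\begin{equation}\label{defJ}
\begin{gathered}
\cJ(u)-\cJ(v)=\int_0^1\!\!\int_X(u-v)\,\Theta(tu+(1-t)v)\,dt,\\
\Theta(u)=\bar S\,\omega_u^n-n\Ric(\omega)\wedge\omega_u^{n-1}.
\end{gathered}
\end{equation}
Note that $\int\Theta(u)=0$. A change of the reference metric within the class changes $\cK$ by a constant. Aubin's energy is $I(u)=I(u,0)$, where
\[
I(u,v)=\int(u-v)(\omega_v^n-\omega_u^n)=\sum_{j=0}^{n-1}\int i\partial(u-v)\wedge\bar\partial(u-v)\wedge\omega_u^j\wedge\omega_v^{n-1-j}.
\]

We use the following known results.
\begin{enumerate}
\item[(F1)] (\cite{Ya,Au}) Let $\Omega$ be a smooth positive volume form. The equation $\omega_u^n=\Omega$ has a solution in $\cH$ if $\int\Omega=1$. The equation $\omega_u^n=e^{\beta u}\Omega$ has one for every $\beta>0$.
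\item[(F2)] (\cite{Ti}) There are $\alpha\in(0,1]$ and $C_\alpha$ such that $\int e^{-\alpha u}\omega^n\le C_\alpha$ for all $u\in\cH$ with $\sup u=0$.
\item[(F3)] (Comparison principle, \cite{GZ}) $\int_{\{u<v\}}\omega_v^n\le\int_{\{u<v\}}\omega_u^n$ for $u,v\in\cH$.
\item[(F4)] (\cite{BB}) If $u_t$, $0\le t\le1$, is the weak geodesic from $\vp\in\cH$ to $\psi\in\cH$, then $\cK(\psi)-\cK(\vp)\ge\int\dot u_0\,(\bar S-S(\omega_\vp))\,d\mu$. Since $|\dot u_0|\le\|\psi-\vp\|_\infty$, it follows that
\[
\cK(\vp)\le\cK(\psi)+\Gamma(\vp)\|\psi-\vp\|_\infty .
\]
\item[(F5)] (\cite{GZ,BBEGZ,Da,BDL1}) Give $\mathcal E^1/\mathbb R$ its strong topology. Then $\cK$ extends to a lower semicontinuous functional with the same infimum, and sets of bounded entropy are relatively compact. The functional $I$ and the action of each $g\in G$ are continuous. The map $u\mapsto\omega_u^n$ is injective, and continuous into the weak topology of measures.
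\end{enumerate}
If $u\in\cH$, $\sup u=0$ and $\omega_u^n=e^{F_u}\omega^n$, then (F2) gives
\begin{equation}\label{alpha}
\omega_u^n(u\le-t)\le\omega_u^n(F_u\ge\alpha t/2)+C_\alpha e^{-\alpha t/2},\qquad t>0 .
\end{equation}

Fix $\lambda\ge1$ with $\Ric(\omega)\ge-(\lambda-1)\omega$. For $\vp\in\cH$, normalized in this section by $\sup\vp=0$, put
\[
H=F-\lambda\vp\ \ge F,\qquad \nu(T)=\mu(H\ge T),\qquad q=\frac{2n}{2n-1}.
\]

\begin{lemma}\label{level}
For all $T>0$ and $N\ge1$,
\[
\nu(T)\le Ce^{-NT}+CN^q\big(\nu(T/2)+\Gamma(\vp)\big)^q .
\]
\end{lemma}

\begin{proof}
Let $E=\{H\ge T\}$ and $m=\mu(E)$. We may assume $m>2C_\alpha e^{-NT}$. As $E$ is compact, there is a smooth $h>0$ with $\int h\,d\mu=1$ and $h\ge\frac1{2m}$ on $E$. Solve $\omega_\rho^n=h\mu$ with $\sup\rho=0$, and put
\[
\delta=\frac{\alpha}{2N+2},\qquad U=\{H+\delta\rho>T/2\}\subset\{H\ge T/2\}.
\]
On $E\setminus U$ we have $-\alpha\rho\ge(2N+2)(H-T/2)\ge(N+1)H$, so $f\le e^H\le e^{-NT}e^{-\alpha\rho}$. By (F2), $\mu(E\setminus U)\le m/2$. Hence $\mu(E\cap U)\ge m/2$.

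By \eqref{eqF}, the choice of $\lambda$ and $\delta\le1$,
\[
\Delta_\vp(H+\delta\rho)\ge-S(\omega_\vp)-\lambda n+\delta\tr_\vp\omega_\rho .
\]
The Laplacian of a smooth function has nonpositive integral over each of its superlevel sets. Also $\tr_\vp\omega_\rho\ge nh^{1/n}$. Integration over $U$ therefore gives
\[
\delta n(2m)^{-1/n}\,\frac m2\le\Gamma(\vp)+(|\bar S|+\lambda n)\,\nu(T/2).
\]
Since $m\le1$, we have $m^{1/q}\le m^{1-1/n}$, and the lemma follows.
\end{proof}

With the constant $C$ of Lemma \ref{level}, fix $\eta\in(0,\frac14]$ such that $C(3\eta)^{q-1}\le\frac18$. Then fix $R_0\ge1$ such that $Ce^{-2^{j+1}R_0}\le\frac18\eta4^{-j}$ for all $j\ge0$. We call $R$ \emph{admissible} for $\vp$ if $R\ge R_0$ and $\nu(R)\le\eta$. Every sufficiently large $R$ is admissible. We also note that, by $\int f\omega^n=1$ and (F2),
\begin{equation}\label{volH}
|\{H\ge T\}|\le e^{-T/2}+C_\alpha e^{-\alpha T/(2\lambda)}\le e^{-cT}\qquad\text{for }T\ge C .
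\end{equation}

\begin{lemma}\label{scale}
\textup{(i)} If $\Gamma(\vp)\le\eps\le\eta$ and $R$ is admissible for $\vp$, then for all $s>0$
\[
\mu(F\ge sR)\le s^{-2}+\eps,\qquad \mu(\vp\le-sR)\le Cs^{-2}+\eps .
\]
\textup{(ii)} If $w\in\cH$ and $\|\omega_w^n-\omega_\vp^n\|\le\eta/2$, then $C(\Ent(w)+1)$ is admissible for $\vp$.
\end{lemma}

\begin{proof}
(i) Let $x_j=\eta4^{-j}$. We claim that $\nu(2^jR)\le x_j+\eps$. This holds for $j=0$. If it holds for $j$, then Lemma \ref{level} with $N=1$ gives
\[
\nu(2^{j+1}R)\le\tfrac18x_j+C(x_j+2\eps)^q\le\tfrac18x_j+\tfrac18(x_j+2\eps)\le x_{j+1}+\eps .
\]
Thus $\nu(sR)\le s^{-2}+\eps$ for $s\ge1$, and this is trivial for $s<1$. Now use $F\le H$ and \eqref{alpha}.

(ii) Jensen's inequality gives $\int b\,\omega_w^n\le\Ent(w)+\log\int e^b\omega^n$ for bounded $b$. Take $b=cT\,\mathbf 1_{\{H\ge T\}}$ and use \eqref{volH}. We obtain
\[
\nu(T)\le\frac\eta2+\frac{\Ent(w)+\log2}{cT}\qquad\text{for }T\ge C.\qedhere
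\]
\end{proof}

The next lemma is the truncation in the dual variable.

\begin{lemma}\label{dual}
Let $0<\eps\le\eta$ and $\Gamma(\vp)\le\eps$, and let $R$ be admissible for $\vp$. Put $\kappa=2^{-n-1}$. There is $w\in\cH$ such that
\[
\|\omega_w^n-\omega_\vp^n\|\le4\eps,\qquad \Ent(w)\le CR,\qquad \cK(w)\le CR\,\eps^\kappa .
\]
\end{lemma}

\begin{proof}
Put $\tau=R\eps^{-1/2}\ge2$, so that $\tau\eps=R^2/\tau=R\eps^{1/2}$. Let
\[
B=\{\vp\le-\tau\},\qquad B'=B\cup\{F>\tau\}.
\]
By Lemma \ref{scale}(i) and (F2),
\begin{equation}\label{smallB}
\mu(F\ge\tau)\le2\eps,\qquad \mu(B')+|B'|\le C\eps .
\end{equation}

\emph{Step 1: the low part of the volume form.}
Choose a smooth $\chi:X\to[0,1]$ with $\chi=1$ on $\{F\le\tau\}$ and $\chi=0$ on $\{F\ge2\tau\}$. Let
\[
c_0=\int(1-\chi)\,d\mu\le2\eps,\qquad \tilde f=\chi f+c_0 .
\]
Then $\tilde f$ is a smooth positive probability density and $\|\tilde f-f\|_1\le4\eps$. Define $w$ by $\omega_w^n=\tilde f\omega^n$ and $\sup w=0$.

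Let $s\ge1$. At a point where $\log\tilde f\ge sR$ we have $\tilde f\le2f$ and $sR/2\le F<2\tau$. Such points exist only if $\eps<16s^{-2}$. By Lemma \ref{scale}(i), $\omega_w^n(\log\tilde f\ge sR)\le40s^{-2}$. Together with \eqref{alpha} this gives
\begin{equation}\label{tailw}
\Ent(w)\le CR,\qquad \omega_w^n(w\le-sR)\le Cs^{-2}\quad(s>0).
\end{equation}

On $B'$ we have $\tilde f\log\tilde f\le3\tau(f+1)$. Off $B'$ we have $\tilde f=f+c_0$, and convexity gives $\tilde f\log\tilde f\le f\log f+c_0(2+\tau)$. Since $F>0$ on $B'\setminus B$, \eqref{smallB} yields
\begin{equation}\label{entw}
\Ent(w)\le\int_{X\setminus B}F\,d\mu+C\tau\eps .
\end{equation}

\emph{Step 2: the high part.}
For $\beta>0$ let $\psi\in\cH$ solve
\[
\omega_\psi^n=e^{\beta(\psi-\vp-\tau)}\mu+e^{\beta\psi}\omega^n .
\]
Evaluating at maximum points of $\psi$ and of $\psi-\vp$ gives $\psi\le\min(0,\vp+\tau)$. At a minimum point of $\psi-\vp$ we have $f\le e^{\beta(\psi-\vp)}(f+1)$. Hence $|\psi-\vp|\le\tau$ when $\beta$ is large.

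The density of $\omega_\psi^n$ is at most $e^{\beta\psi}+k_\beta f\le1+k_\beta f$, where
\[
k_\beta=\min(1,e^{-\beta(\vp+\tau)})\to\mathbf 1_B\qquad\text{as }\beta\to\infty .
\]
We have $(1+f)\log(1+f)\le f\log f+f+1$ and $|\psi|e^{\beta\psi}\le1/\beta$. By dominated convergence and \eqref{smallB}, we can fix $\beta$, depending on $\vp$ and $\eps$, so large that
\begin{equation}\label{entpsi}
\Ent(\psi)\le\int_BF\,d\mu+C\eps,\qquad \int\min(|\psi|,\tau)\,\omega_\psi^n\le C\tau\eps .
\end{equation}
By \eqref{entw} and \eqref{entpsi}, $\Ent(w)\le\Ent(\vp)-\Ent(\psi)+C\tau\eps$. By (F4), $\cK(\vp)\le\cK(\psi)+\tau\eps$. Therefore
\begin{equation}\label{Kw}
\cK(w)\le\cJ(w)-\big(\cJ(\vp)-\cJ(\psi)\big)+C\tau\eps .
\end{equation}

\emph{Step 3: cancellation of the deep parts of $\vp$ and $\psi$.}
We have no bound for $\cJ(\vp)$ or $\cJ(\psi)$ separately, so we estimate the difference. Choose a smooth convex $\theta:\mathbb R\to[-6\tau,\infty)$ with $0\le\theta'\le1$ and $\theta(t)=t$ for $t\ge-5\tau$. For $u\in\cH$ with $u\le0$ put $\hat u=\theta(u)$. Then $\max(u,-6\tau)\le\hat u\le0$, and $\hat u\in\cH$ because $\omega_{\hat u}\ge\theta'(u)\omega_u+(1-\theta'(u))\omega$. The measures $\omega_{\hat u}^n$ and $\omega_u^n$ agree on $\{u>-5\tau\}$, so they give the same mass to its complement.

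Let $W=\{\vp\le-4\tau\}$, $\rho=(\vp+\psi)/3$ and $\rho'=(\hat\vp+\hat\psi)/3$. Since $3(\vp-\rho)=\vp+(\vp-\psi)$ and $|\vp-\psi|\le\tau$,
\[
W\subset\{\vp<\rho-2\tau/3\}\subset B .
\]
By (F3), $\omega_\rho^n(W)\le\mu(B)\le C\eps$. On the open set $X\setminus W$ we have $\hat\vp=\vp$ and $\hat\psi=\psi$. Hence also $\omega_{\rho'}^n(W)=\omega_\rho^n(W)\le C\eps$.

Since $3\omega_\rho=\omega+\omega_\vp+\omega_\psi$, we have $|\Theta(t\vp+(1-t)\psi)|\le C\omega_\rho^n$ for $0\le t\le1$. The same holds for $\hat\vp,\hat\psi,\rho'$. Apply \eqref{defJ} to both pairs. The integrands agree off $W$, and $|\hat\vp-\hat\psi|\le|\vp-\psi|\le\tau$. Thus
\begin{equation}\label{cancel}
\big|\big(\cJ(\vp)-\cJ(\psi)\big)-\big(\cJ(\hat\vp)-\cJ(\hat\psi)\big)\big|\le C\tau\eps .
\end{equation}

\emph{Step 4: conclusion.}
For $u\le0$ we have $I(u)\le\int|u|\,\omega_u^n$, and consequently $I(\hat u)\le6\int\min(|u|,\tau)\,\omega_u^n$. By Lemma \ref{scale}(i), \eqref{tailw} and \eqref{entpsi},
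\[
I(w)+I(\hat w)+I(\hat\vp)\le CR,\qquad I(\hat\psi)\le C\tau\eps .
\]
Moreover, by \eqref{tailw} and \eqref{smallB},
\begin{align*}
I(w,\hat w)&\le\int(\hat w-w)\,\omega_w^n\le\int_{\{w\le-5\tau\}}|w|\,\omega_w^n\le CR^2/\tau,\\
I(\hat w,\hat\vp)&\le6\tau\big(2\omega_w^n(w\le-5\tau)+4\eps+2\mu(B)\big)\le C\tau\eps .
\end{align*}
So each of the pairs $(w,\hat w)$, $(\hat w,\hat\vp)$, $(\hat\psi,0)$ has $I\le CR\eps^{1/2}$. Lemma \ref{holder}, with $A=CR$, gives
\[
|\cJ(w)-\cJ(\hat\vp)|+|\cJ(\hat\psi)|\le CR\,\eps^\kappa .
\]
With \eqref{Kw} and \eqref{cancel}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{struwe}]
Since $\omega$ is cscK, $\cK\ge0$ by (F4), and $\cK$ is $G$-invariant because the Futaki invariant vanishes. The residual $\Gamma$ is also $G$-invariant. Let $r_k$ be the infimum of the numbers that are admissible for some $g^*\omega_k$, $g\in G$. After pulling back $\omega_k$, we may assume that some $R_k\le r_k+1$ is admissible for $\omega_k$. For large $k$, apply Lemma \ref{dual} with $\eps_k=\Gamma(\omega_k)+1/k$, and call the result $w_k$.

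Total variation is invariant under pull-back. So Lemma \ref{scale}(ii) applies to $g^*\omega_k$ and $g^*\omega_{w_k}$ for every $g\in G$, once $4\eps_k\le\eta/2$. By Lemma \ref{holder}, $\Ent\le\cK+C(I+1)$. Using Theorem B we get
\[
R_k\le C\Big(1+\inf_{g\in G}\Ent(g^*\omega_{w_k})\Big)\le C\big(1+\cK(w_k)\big)\le C+CR_k\eps_k^\kappa .
\]
Hence $R_k$ is bounded. It follows that $\Ent(w_k)$ is bounded and $\cK(w_k)\to0$.

By (F5), a subsequence of $w_k$ converges strongly to a minimizer of $\cK$. By Theorem B there is then $g\in G$ such that $I(g^*\omega_{w_k})\to0$. Lemma \ref{holder} gives $\cJ(g^*\omega_{w_k})\to0$, so $\Ent(g^*\omega_{w_k})\to0$. Finally, Pinsker's inequality $\|\omega_u^n-\omega^n\|^2\le2\Ent(u)$ gives
\[
\|g^*\omega_k^n-\omega^n\|\le4\eps_k+\big(2\Ent(g^*\omega_{w_k})\big)^{1/2}\to0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Take $\eta_*=\eta/2$. By \eqref{volH}, each $\omega_k$ satisfies $\nu(T)\le\eta/2+Le^{-cT}$ for $T\ge C$. So one number $R$ is admissible for all $k$. Apply Lemma \ref{dual} with $\eps_k=\Gamma(\omega_k)+1/k$. By (F5), along a subsequence $w_k$ converges strongly to some $w\in\mathcal E^1$, with
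\[
\cK(\omega_w)\le\cK(\omega),\qquad \omega_k^n\to\omega_w^n\ \text{ weakly}.
\]

Let $\tilde\omega$ be any other K\"ahler metric in $[\omega]$. By Lemma \ref{scale}(i), the $\omega_k^n$-measure of $\{\omega_k^n\ge e^{sR}\omega^n\}$ is at most $s^{-2}+\eps_k$ for all $s>0$. Hence, for large $k$, the hypothesis of the theorem also holds for the reference metric $\tilde\omega$, with its own $\eta_*$ and another $L$. Repeating the argument along a further subsequence, we get a finite energy current with K-energy at most $\cK(\tilde\omega)$ and Monge--Amp\`ere measure $\omega_w^n$. By (F5) this current is $\omega_w$.

Thus $w$ minimizes $\cK$ on $\mathcal E^1$. Chen and Cheng \cite[Part II]{CC} proved that every such minimizer is the potential of a smooth cscK metric.
\end{proof}

\section{Proof of the main theorems}
In this section $\omega$ is cscK, so that $\Theta(0)=0$. Let $\Delta=\tr_\omega\ddb$. Let $\cG$ be its Green operator, which annihilates constants and takes values in functions of mean zero. The Lichnerowicz operator of $\omega$ is
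\[
\mathcal Lv=\Delta^2v+\langle\Ric(\omega),\ddb v\rangle .
\]
Let $\cN$ be the space of real functions of mean zero in its kernel. It is finite dimensional, and the gradients of its elements are real holomorphic vector fields. For $\vp\in\cH$ put
\[
D=D(\vp)=\sum_{j=1}^n\|\omega_\vp^j-\omega^j\|_1,\qquad \sigma_j=\frac{\omega_\vp^j\wedge\omega^{n-j}}{\omega^n}.
\]
Then $\sigma_n=f$ and $\|\sigma_j-1\|_1\le CD$. Stokes' theorem, Maclaurin's inequality and the positivity of $\omega_\vp$ give
\begin{equation}\label{sigma}
\int\sigma_j\,\omega^n=1,\qquad \sigma_j\ge f^{j/n},\qquad |\omega_\vp^j|\le C_n\sigma_j .
\end{equation}
We shall prove the following local stability estimate.

\begin{lemma}\label{local}
There are $\delta,C>0$ such that $D(\vp)\le C\,\Gamma(\vp)$ whenever $\vp\in\cH$, $D(\vp)\le\delta$, and $\vp\perp\cN$ in $L^2(\omega^n)$.
\end{lemma}

The orthogonality is taken in a Hilbert norm that is unrelated to $D$. As in \cite{CLT}, we must know that imposing it increases the strong distance by at most a constant factor.

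\begin{lemma}\label{weak}
If $\omega'\in[\omega]$ is a K\"ahler metric and $D(\omega')$ is small enough, there is $g\in G$ such that $g^*\omega'=\omega_\vp$ with $\vp\perp\cN$ and $D(\vp)\le CD(\omega')$.
\end{lemma}

\begin{proof}
Let $P(\omega')\in\cN$ be the orthogonal projection of the potential $\cG(\tr_\omega\omega')$. Since $\cN$ is a finite dimensional space of smooth functions, $P$ is Lipschitz for the $L^1$ norm of forms.

For $h\in\cN$, let $g_h\in G$ be the time one flow of the gradient of $h$, normalized so that $g_h^*\omega=\omega+\ddb h+O(|h|^2)$. For $|h|\le1$ we have $\|g_h^*\omega'^j-g_h^*\omega^j\|_1\le CD(\omega')$. Hence
\[
|h-P(g_h^*\omega')|\le C_1\big(|h|^2+D(\omega')\big).
\]
If $D(\omega')$ is small, the map $h\mapsto h-P(g_h^*\omega')$ sends the closed ball of radius $2C_1D(\omega')$ into itself. By Brouwer's theorem it has a fixed point $h$. Then $P(g_h^*\omega')=0$ and $D(g_h^*\omega')\le C(D(\omega')+|h|)\le CD(\omega')$.
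\end{proof}

Next we show that the metric is, to first order in $L^1$, a linear function of the truncated logarithm of its volume form. Fix $r\in(1,q)$; note that $r<2$. Write
\[
F_t=\max(-t,\min(F,t)),\qquad a=F_1,\qquad Q=f\,\Delta_\vp F .
\]
By \eqref{eqF},
\begin{equation}\label{eqQ}
Q\,\omega^n=(\bar S-S(\omega_\vp))\,\mu-\big(\Theta(\vp)-\Theta(0)\big),\qquad \|Q\|_1\le\Gamma(\vp)+CD .
\end{equation}

\begin{lemma}\label{expansion}
Suppose that $\Gamma(\vp)\le D$ and that $D>0$ is small enough. Then, for $0<t\le1$ and $1\le K\le1/D$,
\begin{gather}
\|\nabla F_t\|_1\le C\big(t\|Q\|_1\big)^{1/2},\qquad |\{|F|\ge t\}|\le C(D/t)^q,\label{e1}\\
\|a\|_r\le CD,\qquad \|a-F_{KD}\|_r\le CK^{1-q/r}D,\qquad \Big|\int a\,\omega^n\Big|\le CD^r,\label{e2}\\
\big\|\omega_\vp^j-\omega^j-j\,\ddb\cG a\wedge\omega^{j-1}\big\|_1\le CD^r\log(1/D),\qquad 1\le j\le n.\label{e3}
\end{gather}
\end{lemma}

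\begin{proof}
\emph{Step 1: the region $|F|<1$.}
Integration by parts gives
\[
\int_{\{|F|<t\}}|\partial F|_{\omega_\vp}^2\,d\mu=-\int F_t\,Q\,\omega^n\le t\|Q\|_1 .
\]
We have $|\partial F|_\omega^2\le n\sigma_1|\partial F|^2_{\omega_\vp}$, and $f\ge e^{-1}$ on $\{|F|<1\}$. By the Cauchy--Schwarz inequality, every measurable $E\subset\{|F|<t\}$ satisfies
\[
\int_E|\nabla F|\,\omega^n\le C\big(t\|Q\|_1\big)^{1/2}\big(|E|+D\big)^{1/2}.
\]
This proves the first estimate in \eqref{e1}.

Since $\|f-1\|_1\le CD$, we have $|\{|F|>t/2\}|\le CD/t$. Take $E=\{t/2<|F|<t\}$ and use $\|Q\|_1\le CD$. This gives $\|F_t-F_{t/2}\|_{W^{1,1}}\le CD$. On $\{|F|\ge t\}$ we have $|F_t-F_{t/2}|=t/2$. So the Sobolev embedding $W^{1,1}\subset L^q$ proves the second estimate in \eqref{e1}. Integrating it against $t^{r-1}dt$ gives the first two estimates in \eqref{e2}.

\emph{Step 2: the region $F\ge1$.}
Let $\vp_0=\cG\Delta\vp$ be the potential of mean zero, so that $\|\vp_0\|_1\le CD$. Since $\Delta\vp_0\ge-n$, the mean value inequality gives $\sup\vp_0\le C(s^{-2n}D+s^2)$ for all small $s>0$. Hence $\sup\vp_0\le\frac1{8\lambda}$ when $D$ is small. The function $H=F-\lambda(\vp_0-\sup\vp_0)$ of Section 2 then satisfies
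\[
\{H\ge\tfrac12\}\subset\{F\ge\tfrac14\}\cup\{\vp_0\le-\tfrac1{8\lambda}\}.
\]
Both sets on the right have $\omega^n$-measure at most $CD$, and $\|\mu-\omega^n\|\le CD$. Thus $\nu(\frac12)\le CD$. Lemma \ref{level}, with $T=1$ and $N=2\log(1/D)$, gives
\begin{equation}\label{highF}
\mu(F\ge1)\le CD^2+C\big(D\log(1/D)\big)^q\le CD^r .
\end{equation}

\emph{Step 3: the functions $\sigma_j$.}
The quantity $|f^{j/n}-1-\frac jna|$ is at most $C|a|^r$ on $\{F<1\}$, and at most $3f$ on $\{F\ge1\}$. By Step 1 and \eqref{highF}, its integral is at most $CD^r$. The case $j=n$ gives the last estimate in \eqref{e2}. By \eqref{sigma} we then have
\[
\|\sigma_j-f^{j/n}\|_1=1-\int f^{j/n}\omega^n\le CD^r .
\]
Therefore
\begin{equation}\label{sigmalin}
\big\|\sigma_j-1-\tfrac jna\big\|_1\le CD^r .
\end{equation}

\emph{Step 4: the forms $\omega_\vp^j$.}
As $\Delta\vp=n(\sigma_1-1)$, we have $\Delta\vp=a+b$ with $\|b\|_1\le CD^r$. So $\ddb\vp=A+B$, where $A=\ddb\cG a$ and $B=\ddb\cG b$. The Calder\'on--Zygmund operator $\ddb\cG$ is bounded on $L^r$ and is of weak type $(1,1)$. Hence
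\[
\|A\|_r\le CD,\qquad |\{|B|>s\}|\le CD^r/s\quad(s>0).
\]
The set $Y=\{|A|>1\}\cup\{|B|>1\}$ has $|Y|\le CD^r$.

Off $Y$, the form in \eqref{e3} has norm at most $C(|A|^r+|B|)$. Its integral there is at most
\[
CD^r+C\int_0^1\min(1,D^r/s)\,ds\le CD^r\log(1/D).
\]
On $Y$, its norm is at most $C(\sigma_j+1+|A|)$ by \eqref{sigma}. By \eqref{sigmalin} and H\"older's inequality, its integral there is at most $C(D^r+|Y|+D|Y|^{1-1/r})\le CD^r$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
If the lemma fails, there is a sequence of potentials $\vp\perp\cN$ of mean zero with $0<D\to0$ and $\Gamma(\vp)/D\to0$. We omit the index of the sequence.

For each fixed $K$, the functions $F_{KD}/D$ are bounded in $W^{1,1}$ by \eqref{eqQ} and \eqref{e1}. They are therefore relatively compact in $L^r$. By \eqref{e2}, so are the functions $a/D$, and their limits have mean zero. Along a subsequence, $a/D\to\Delta v$ in $L^r$ for some $v\in W^{2,r}$ of mean zero. By \eqref{e3},
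\begin{equation}\label{strong}
\frac{\omega_\vp^j-\omega^j}{D}\longrightarrow j\,\ddb v\wedge\omega^{j-1}\quad\text{in }L^1,\qquad 1\le j\le n .
\end{equation}
The norms of the left sides add up to $1$, so $v\ne0$. The case $j=1$ gives $\vp/D\to v$ in $L^1$, so $v\perp\cN$. We reach a contradiction by showing that $\mathcal Lv=0$.

Insert \eqref{strong} in \eqref{eqQ}, and use the identity
\[
n(n-1)\Ric(\omega)\wedge\ddb v\wedge\omega^{n-2}=\big(\bar S\Delta v-\langle\Ric(\omega),\ddb v\rangle\big)\omega^n ,
\]
whose left side is read as zero if $n=1$. We obtain
\begin{equation}\label{Qlim}
Q/D\longrightarrow-\langle\Ric(\omega),\ddb v\rangle\quad\text{in }L^1 .
\end{equation}
In particular the functions $Q/D$ are uniformly integrable. Since $|\{|F|>\frac12\}|\to0$,
\begin{equation}\label{defect}
\int_{\{\frac12<|F|<1\}}|\partial F|^2_{\omega_\vp}d\mu=-\int(F_1-F_{1/2})\,Q\,\omega^n\le\int_{\{|F|>\frac12\}}|Q|\,\omega^n=o(D).
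\end{equation}

Fix a smooth function $Z$ on $\mathbb R$ with $Z(t)=t$ for $|t|\le\frac12$ and with $Z'$ supported in $(-1,1)$. Then
\[
f\Delta_\vp Z(F)=Z'(F)\,Q+Z''(F)\,f\,|\partial F|^2_{\omega_\vp}.
\]
So $\|f\Delta_\vp Z(F)-Q\|_1=o(D)$ by \eqref{defect}. Also $\|Z(F)-a\|_1=o(D)$ by \eqref{e1}. For $\zeta\in C^\infty(X)$, integration by parts gives
\[
\int\zeta\,\Delta_\vp Z(F)\,d\mu=\int Z(F)\,\Delta\zeta\,\omega^n+n\int Z(F)\,\ddb\zeta\wedge(\omega_\vp^{n-1}-\omega^{n-1}).
\]
The last term is $o(D)$ by \eqref{strong}, because $Z(F)$ is bounded and tends to zero in measure. Divide by $D$ and use \eqref{Qlim}. In the limit,
\[
-\int\zeta\,\langle\Ric(\omega),\ddb v\rangle\,\omega^n=\int\Delta v\,\Delta\zeta\,\omega^n .
\]
Thus $\mathcal Lv=0$ in the sense of distributions. By elliptic regularity $v\in\cN$, which contradicts $0\ne v\perp\cN$.
\end{proof}

We now combine the local estimate with the compactness of Section 2.

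\begin{proof}[Proof of Theorem \ref{main}]
We may take the reference metric $\omega$ to be cscK. If the theorem fails, there are $\omega_k$ with $d(\omega_k,\cM)>k\,\Gamma(\omega_k)$. Both sides are $G$-invariant. By \eqref{sigma}, $d(\omega_k,\cM)\le D(\omega_k)\le C$, so $\Gamma(\omega_k)\to0$.

By Lemmas \ref{struwe} and \ref{volume}, after passing to a subsequence and pulling back, $D(\omega_k)\to0$. By Lemma \ref{weak} we may also assume that $\omega_k=\omega_{\vp_k}$ with $\vp_k\perp\cN$. Lemma \ref{local} now gives $d(\omega_k,\cM)\le D(\vp_k)\le C\,\Gamma(\omega_k)$ for large $k$, a contradiction. The statements on $\operatorname{Ca}$ follow from $\Gamma^2\le\operatorname{Ca}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
The diameter bound is contained in Lemma \ref{systole}. Inequality \eqref{toruseq} is invariant under scaling. So we may assume that $X=\mathbb C^n/\Lambda$, that $\omega$ is Euclidean, and that $\diam(X,\omega)=1$.

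Let $e_1,\dots,e_{2n}$ be a real orthonormal basis. Choose a point of $\Lambda$ within distance $1$ of each $4ne_i$. These points generate a sublattice $\Lambda'$, which lies in a compact set of lattices depending only on $n$. Passing to the cover $\mathbb C^n/\Lambda'$ multiplies both integrals in \eqref{toruseq} by the same number. Also $\bar S=0$, so $\Gamma(\omega')=2\int S(\omega')_-\,\omega'^n$. After a bounded rescaling, it is therefore enough to prove $D\le C\,\Gamma$ with one constant for a compact family of flat tori of volume one.

On a flat torus $\lambda=1$, $\Theta=0$, $\cK=\Ent$ and $\|Q\|_1=\Gamma$. The constants in Lemmas \ref{level}--\ref{dual} and \ref{expansion} then depend only on $n$, on the constants in (F2), and on those in the Sobolev, Green operator, mean value and Calder\'on--Zygmund estimates. All of these are uniform in a compact family. For (F2), note that the proof in \cite{Ti} uses only a bound for the Green function and H\"ormander's estimate on a fixed finite number of Euclidean balls.

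Since $D\le C$, we may assume that $\Gamma$ is small. We may also assume $\Gamma>0$, since otherwise $F$ is constant by \eqref{eqF}, and $D=0$ by Lemma \ref{volume}. Choose an admissible $R$ within $1$ of the infimum of the admissible numbers, and apply Lemma \ref{dual} with $\eps=\Gamma$. By Lemma \ref{scale}(ii),
\[
R\le C(1+\Ent(w))\le C+CR\,\Gamma^\kappa .
\]
So $R\le C$ and $\Ent(w)\le C\,\Gamma^\kappa$. Pinsker's inequality and Lemma \ref{volume} give $D\le C\,\Gamma^{\kappa/4}$. In particular $D$ is small.

If $D\le\Gamma$ we are done. Otherwise Lemma \ref{expansion} applies. By \eqref{e3},
\[
D\le C\|a\|_r+CD^r\log(1/D).
\]
Apply the Sobolev--Poincar\'e inequality to $F_{KD}$, and use \eqref{e1} and \eqref{e2}. We get
\[
D\le C(KD\,\Gamma)^{1/2}+CK^{1-q/r}D+CD^r\log(1/D).
\]
Fix $K$ so that the second term is at most $D/4$. When $\Gamma$ is small, $KD\le1$ and the third term is also at most $D/4$. Hence $D\le C\,\Gamma$.
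\end{proof}

\begin{proof}[Proof of Corollary \ref{gromov}]
A compact K\"ahler manifold with the integral cohomology ring of a torus is a complex torus \cite{Cat}. So $X_k=\mathbb C^n/\Lambda_k$, in coordinates in which the flat metric in $[\omega'_k]$ is Euclidean.

By Lemma \ref{systole}, the dual lattices have shortest vectors bounded below and covolumes bounded above. By Mahler's compactness theorem, a subsequence of $\Lambda_k$ converges to a lattice $\Lambda$. There are thus real linear maps tending to the identity which induce diffeomorphisms $\mathbb C^n/\Lambda\to X_k$. The right side of \eqref{toruseq} tends to zero, and the claim follows.
\end{proof}

\section{Appendix}
The first lemma uses an iteration of the Cauchy--Schwarz inequality due to B\l ocki \cite{Bl}; compare \cite[Lemma 1.9]{BBEGZ}. We give the proof because the dependence on $A$ matters.

\begin{lemma}\label{holder}
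Let $\omega$ be any K\"ahler metric with $\int\omega^n=1$. If $A\ge1$ and $u,v\in\cH$ satisfy $I(u),I(v)\le A$, then
\[
|\cJ(u)-\cJ(v)|\le CA\big(I(u,v)/A\big)^{2^{-n}} .
\]
In particular $|\cJ(u)|\le C(I(u)+1)$.
\end{lemma}

\begin{proof}
Put $h=u-v$, $u_t=tu+(1-t)v$ and $m=u_{1/2}$. Aubin's functional $J$ is convex along segments and satisfies $I/(n+1)\le J\le I$. Hence $I(u_t)\le(n+1)A$. The quasi-triangle inequality \cite[Theorem 1.8]{BBEGZ} gives $I(u,v)\le C(I(u)+I(v))\le CA$. Let
\[
b_p=\int i\partial h\wedge\bar\partial h\wedge\omega^p\wedge\omega_m^{n-1-p},\qquad 0\le p\le n-1 .
\]
Then $b_0\le I(u,v)$. For $p\le n-2$, Stokes' theorem gives
\[
b_p-b_{p+1}=\int i\partial h\wedge\bar\partial m\wedge(\omega_u-\omega_v)\wedge\omega^p\wedge\omega_m^{n-2-p}.
\]
Since $\omega_u,\omega_v\le2\omega_m$, the Cauchy--Schwarz inequality yields $b_{p+1}\le b_p+4(b_pI(m))^{1/2}$. By induction,
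\begin{equation}\label{bp}
\sum_pb_p\le CA\big(I(u,v)/A\big)^{2^{1-n}} .
\end{equation}

We can write $\Theta(u_t)-\Theta(0)=\ddb u_t\wedge\Xi_t$, where $\Xi_t$ is a closed real $(n-1,n-1)$-form with $\pm\Xi_t\le C\sum_j\omega_{u_t}^j\wedge\omega^{n-1-j}$. Integrate by parts, and use the Cauchy--Schwarz inequality and $\omega_{u_t}\le2\omega_m$. This gives
\[
\Big|\int h\,\big(\Theta(u_t)-\Theta(0)\big)\Big|\le C\Big(\sum_pb_p\Big)^{1/2}I(u_t)^{1/2}.
\]
Since $\int\Theta(0)=0$, the Poincar\'e inequality gives $|\int h\,\Theta(0)|\le Cb_{n-1}^{1/2}$. The lemma follows from \eqref{defJ} and \eqref{bp}.
\end{proof}

\begin{lemma}\label{volume}
If $\int\omega^n=1$, then $D(\vp)\le C_n\|f-1\|_1^{1/2}$ for every $\vp\in\cH$.
\end{lemma}

\begin{proof}
Let $s=\|f-1\|_1\le2$. We have $\|f^{j/n}-1\|_1\le s$. By \eqref{sigma}, $\|\sigma_j-f^{j/n}\|_1=1-\int f^{j/n}\omega^n\le s$. So $z=\sum_j|\sigma_j-1|$ satisfies $\|z\|_1\le2ns$. It is enough to prove the pointwise bound
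\[
\sum_j|\omega_\vp^j-\omega^j|\le C_n(z+z^{1/2}).
\]
Where $z\ge1$, this follows from \eqref{sigma}. Where $z\le1$, the eigenvalues $\lambda_i$ of $\omega_\vp$ with respect to $\omega$ satisfy
\[
\sum_i(\lambda_i-1)^2=n^2\sigma_1^2-n(n-1)\sigma_2-2n\sigma_1+n\le C_nz ,
\]
with the term in $\sigma_2$ absent if $n=1$. This gives the bound there as well.
\end{proof}

\begin{lemma}\label{systole}
Let $\omega'$ be a K\"ahler metric on $X=\mathbb C^n/\Lambda$ in the class of the Euclidean metric $\omega$. Let $V$ be its volume, and let $\xi$ be a shortest nonzero vector of the dual lattice. Then
\[
\sys(\omega')\le V|\xi|,\qquad \diam(X,\omega)\le\frac{C_nV}{\sys(\omega')},\qquad \sys(\omega')\le C_nV^{1-\frac1{2n}} .
\]
\end{lemma}

\begin{proof}
The vector $\xi$ defines a linear map $u:X\to\mathbb R/\mathbb Z$ whose fibres are nonzero in homology. The form $i\partial u\wedge\bar\partial u$ has constant coefficients, so $\int i\partial u\wedge\bar\partial u\wedge\omega'^{n-1}$ depends only on the class of $\omega'$. That is, $\int|du|_{\omega'}^2\,dV_{\omega'}=V|\xi|^2$. By the coarea formula and the Cauchy--Schwarz inequality,
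\[
\sys(\omega')\le\int|du|_{\omega'}\,dV_{\omega'}\le V|\xi| .
\]
The diameter of $(X,\omega)$ is the covering radius of $\Lambda$, which is at most $C_n/|\xi|$ by the transference theorem \cite{Ba}. Finally, the dual lattice has covolume $1/V$, so $|\xi|\le C_nV^{-1/(2n)}$ by Minkowski's theorem.
\end{proof}

\end{document}
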